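\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\renewcommand{\b}[1]{\mathbf{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ev}{\mathrm{ev}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\begin{document}

\title{Small Zeros of Pairs of Quadratic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Consider two quadratic forms $Q_1,Q_2$ in $n$ variables, not both zero, over a number field $k$ of degree $d$ and discriminant $\Delta_k$. A \emph{zero} of the pair is a non-zero vector at which both forms vanish. It is \emph{nonsingular} if the two gradients are independent there, and the pair is nonsingular if all its zeros over $\overline{k}$ are. We ask when there is a zero over $k$, and how far one must search to find it.

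For nonsingular pairs the Hasse principle and weak approximation were proved for $n\ge 9$ by Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CTSSD}, and for $n=8$ by Heath-Brown \cite[Theorem 1]{HB}. Colliot-Th\'el\`ene \cite{CT} gave a second proof for $n=8$, and Molyakov \cite{Mol} treated singular pairs in 8 variables. Very recently Wei \cite{Wei} has settled the case $n=7$, together with singular pairs in 6 variables, where the Brauer--Manin obstruction intervenes. None of these results bounds the size of the zero.

For a single form Cassels \cite{Cas} showed that an isotropic form of height $H$ over $\Q$ has a zero of height $O_n(H^{(n-1)/2})$, and an example of Kneser shows that the exponent is best possible. Generalizations are surveyed by Fukshansky \cite{Fuk}. For systems in many variables there are search bounds coming from the circle method, see van Ittersum \cite{vI}.

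Our first result makes the theorems of Heath-Brown and Wei for nonsingular pairs quantitative, with a polynomial bound. We write $H(\cdot)$ for the absolute multiplicative Weil height, so that $H(Q_1,Q_2)$ is the height of the vector of all the coefficients, and we put
\[B=2|\Delta_k|H(Q_1,Q_2).\]
The absolute value $|\cdot|_v$ extends one of the usual absolute values on $\Q$, and $\|\cdot\|_v$ is the corresponding maximum norm.

\begin{theorem}\label{T1}
Let $Q_1,Q_2$ be a nonsingular pair in $n\ge 7$ variables, with a zero over every completion of $k$. Let $m\ge 2$ be an integer, and for each place $v\mid m\infty$ let $\x_v$ be a zero over $k_v$ with $\|\x_v\|_v=1$. Then there is a zero $\x\in k^n$ such that
\[\|\x-\x_v\|_v\le |m|_v\quad(v\mid m),\qquad \|\x-\x_v\|_v\le m^{-1}\quad(v\mid\infty),\]
and $H(\x)\le (mB)^{C}$, where $C$ depends only on $n$ and $d$.
\end{theorem}

If no approximation is required we can allow arbitrary singularities, and we can describe how the exponent depends on $n$.

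\begin{theorem}\label{T2}
Let $Q_1,Q_2$ be any pair of quadratic forms over $k$, other than a nonsingular pair in $4$, $5$ or $6$ variables. If the pair has a zero over $k$ then it has one with
\[H(\x)\ll_{n,d}B^{Cn^2},\]
where $C$ depends only on $d$.
\end{theorem}

Thus there is an analogue of Cassels' theorem for every pair in 7 or more variables. In contrast to the case of one form, the quadratic growth of the exponent cannot be avoided.

\begin{theorem}\label{T3}
For each $n\ge 24$ there are pairs of forms in $n$ variables over $\Q$, of arbitrarily large height, which have rational zeros, but for which every rational zero satisfies
\[H(\x)\gg_n H(Q_1,Q_2)^{(n-7)^2/16}.\]
\end{theorem}

The exponent in Theorem \ref{T2} is therefore optimal over $\Q$, apart from the value of $C$, which we have not tried to compute.

We should say clearly what is not proved. The Hasse principle is conjectured for nonsingular pairs in 6 variables. It is known in general only conditionally, by Wittenberg \cite{Wit} and by Morgan and Skorobogatov \cite{MS}, and we do not settle it. Nor do we obtain a search bound for the pairs excluded from Theorem \ref{T2}.

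The central step is Proposition \ref{P1}, a quantitative form of Salberger's method \cite{Sal} for constructing zero-cycles. For that method see also Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer \cite{CTSkSD}. As in the work of Harpaz and Wittenberg \cite{HW} we can use norms in place of primes. The proposition converts a solution of uncontrolled size into a small one, over an extension of odd degree. This allows us to quote Wei's theorem on conics (Lemma \ref{wei}) as it stands, without making its proof effective. The plan of passing through a conic comes from \cite{HB}, \cite{CT} and \cite{Wei}, and the fibrations which we use for singular pairs and for weak approximation go back to \cite{CTSSD}.

\section{Small Objects}\label{small}

Until the end of Section \ref{secT1} we work with a parameter $B\ge 2$. An algebraic number is called \emph{small} if it has degree $O(1)$ and height $B^{O(1)}$, and a number field is small if it has a small generator. Vectors, polynomials, varieties, morphisms and \'etale algebras are small if they are described by $O(1)$ polynomials, of degree $O(1)$ in $O(1)$ variables, with small coefficients. Whenever we assert that small data give rise to a small object, the constants in the conclusion depend only on those in the hypotheses. In particular $n=O(1)$. The letter $F$ will always denote a small number field.

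A \emph{small set of places} $S$ consists of the infinite places and those dividing some small even positive integer $D$. We use the same letter $S$ for the corresponding set in any number field.

Algebraic constructions preserve smallness, by the following principle.

\begin{lemma}\label{unif}
Let $Z$ be a constructible subset of an affine space over $\Q$, and fix a collection, possibly infinite, of constructible conditions over $\Q$. Suppose that for every field $E\supseteq\Q$ and every $a\in Z(E)$ there is a finite list $b$ of elements of $E$ such that $(a,b)$ satisfies one of the conditions. Then one can always take $b$ to be the value at $a$ of one of finitely many lists of rational functions. In particular $b$ may be taken small when $a$ is small.
\end{lemma}

To see this, apply the hypothesis to the generic point of a component of $Z$. The resulting list of rational functions works on a dense open subset of that component, and one concludes by Noetherian induction.

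We use the lemma without further comment for linear algebra, for choices in general position, for Nullstellensatz identities and for resolution of singularities. We also use the fact that roots and factors of small non-zero polynomials are small.

\begin{lemma}\label{odd}
If a small pair over $F$ has a small zero over a small extension of odd degree, then it has a small zero over $F$.
\end{lemma}

Over any field of characteristic zero, a pair with a zero over an extension of odd degree has a zero over the ground field, by the theorems of Amer--Brumer \cite{Bru} and Springer \cite{Spr}. We apply Lemma \ref{unif}, taking $a$ to consist of the two forms, a monic polynomial $G$ of odd degree, and a vector which is a zero modulo each irreducible factor of $G$.
\bigskip

We need Cassels' theorem in the following form, due to Vaaler \cite{Vaa}.

\begin{lemma}\label{cas}
Let $Q\ne0$ be a quadratic form in $n$ variables over a number field $E$. If $Q$ has a non-trivial zero in a subspace $Z\subseteq E^n$, it has one in $Z$ with
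$H(\x)\ll_{n,[E:\Q]}(|\Delta_E|H(Q))^nH(Z)$.
\end{lemma}

It follows that the hyperbolic planes in a small form can be split off by a small change of variables. Moreover, if a small nondegenerate form represents a small number then it does so at a small vector.

By Minkowski's theorems, a field of degree $O(1)$ is small if and only if its discriminant is small, or equivalently if it is unramified over $\Q$ outside a small set. It then has a small integral basis.

\begin{lemma}\label{ideal}
Let $S$ be a small set of places.
\begin{enumerate}
\item[(i)] If $\lambda\in F^*$ has even valuation everywhere outside $S$, then $\lambda$ is a small number times a square.
\item[(ii)] For any integral ideal $\fa$ of $F$ prime to $S$ there is an $\eta\in F^*$, which is a square at each place of $S$, such that $\eta\fa$ is integral and of small norm.
\item[(iii)] There is a small prime $\ell\notin S$ which splits completely in $F$.
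\end{enumerate}
\end{lemma}

For (i) we may assume that $\lambda$ is not a square. The field $F(\sqrt\lambda)$ is unramified outside a small set, and so has a small generator $\gamma$. We take $(\gamma-\gamma')^2$, where $\gamma'$ is the conjugate over $F$.

For (ii) put $X=N(\fa)^{-1/[F:\Q]}$. The lattice $4D\fa^{-1}$ has a non-zero element with all conjugates at most $B^{O(1)}X$. Multiplying this by a small integral basis we see that the covering radius is at most $B^{O(1)}X$. Hence $1+4D\fa^{-1}$ contains a totally positive $\eta\neq 0$ with all conjugates at most $B^{O(1)}X$, and this suffices.

For (iii) let $P$ be the minimal polynomial of a small non-zero integral generator of the Galois closure of $F$. Choose a small multiple $z$ of $D\,{\rm disc}(P)$ for which the integer $P(zP(0))/P(0)$ is not $0$ or $\pm1$. This integer is congruent to 1 modulo $z$, and any prime factor will do.

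\section{Local Conditions}

All our local approximations will be made using the following result.

\begin{lemma}\label{loc}
Let $\phi:V\to\A^s$ be a small smooth morphism over $F$, and let $S$ be a small set of places such that $V(F_v)\neq\emptyset$ for each $v\in S$. Then there is a small $\b b\in F^s$ which lies in $\phi(V(F_v))$ for each $v\in S$. One may impose either of the following extra conditions.
\begin{enumerate}
\item[(i)] Given a small prime $\ell\notin S$, the point $\b b$ is integral at all places outside $S$ not dividing $\ell$.
\item[(ii)] Given $O(1)$ small irreducible polynomials $P_j\in F[u_1,\dots,u_s,t]$, each involving $t$, every $P_j(\b b,t)$ is irreducible in $F[t]$.
\end{enumerate}
\end{lemma}

By restriction of scalars, using a small integral basis, we may suppose that $F=\Q$. For (ii) we note here that, in the new coordinates $\b z$, the field $F(\b z)[t]/(P_j)$ is a finite extension of $\Q(\b z)$. We replace $P_j$ by the minimal polynomial of a small primitive element, which defines the same algebra at all $\b z$ outside a small hypersurface. The inverse image of that hypersurface may be removed from $V$, since $\phi$ is open on local points.

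Below, $p$ runs over $S$, and $q,q_1,q_2$ are small positive multiples of $D$, independent of $p$. We put $r_p(q)=|q|_p$ for finite $p$, and $r_\infty(q)=q^{-1}$. Given $O(1)$ small non-zero rationals $c$, there is a $q$ with $r_p(q)\le|c|_p\le r_p(q)^{-1}$ for all $c$ and all $p$. We call a family of vectors $w_p$ \emph{bounded} if $\|w_p\|_p\le r_p(q)^{-1}$ for some $q$.

We first record a version of Hensel's Lemma. Let $\psi:W\to\A^e$ be small and smooth, with $W$ affine, and let $w_p\in W(\Q_p)$ be bounded. Then there is a $q_1$ such that every point within $r_p(q_1)$ of $\psi(w_p)$ is the image of a point of $W(\Q_p)$ within distance 1 of $w_p$. Indeed, we may assume that $\psi$ is a coordinate projection. There is a small identity $\sum h_jg_j=1$ on $W$ with the following property. On the set $g_j\ne0$ the variety $W$ is defined by equations for which some maximal Jacobian minor, not involving the coordinates of $\A^e$, divides $g_j$. The identity shows that for each $p$ we have $|g_j(w_p)|_p\ge r_p(q)$ for some $j$. Newton's iteration now proves the assertion.

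We next show that $V$ has bounded points. On covering $V$ by $O(1)$ small affine open sets, and treating these separately, we may suppose that $V$ is affine. Choose a small smooth projective compactification whose boundary has strict normal crossings. It is covered by $O(1)$ charts $W_j=\{g_j\neq0\}$, for small forms $g_j$, on each of which there is a small \'etale map $(z_1,\dots,z_e)$ to $\A^e$ such that the boundary is $z_1\cdots z_c=0$. By the Nullstellensatz, a point of $V(\Q_p)$, normalized in projective coordinates, has $|g_j|_p\ge r_p(q)$ for some $j$. It is therefore bounded as a point of $W_j$. By the previous paragraph we can move it, keeping it bounded on $W_j$, so that $|z_i|_p\ge r_p(q_1)$ for every $i$. The affine coordinates on $V$ are small polynomials in those on $W_j$ and in $(z_1\cdots z_c)^{-1}$. Thus the new point is bounded on $V$.

Applying Hensel's Lemma to $\phi$ we obtain bounded points $\b b_p$, and an integer $q$, such that the ball of radius $r_p(q)$ about $\b b_p$ lies in $\phi(V(\Q_p))$. We may suppose that $\|\b b_p\|_p\le r_p(q)^{-1}$. Let $q_2$ be the part of $q$ composed of primes dividing $D$, and let $L$ be the least power of $\ell$ exceeding $2q^2$. Choose $\b c\in\Z^s$ congruent to $q_2L\b b_p$ modulo $q_2^2\Z_p$ for each $p\mid D$, and within $q_2^2$ of $q_2L\b b_\infty$. Then $\b b=\b c/(q_2L)$ is small, lies in all the balls, and is within $(2q)^{-1}$ of $\b b_\infty$. This proves (i).

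For (ii) we start from such a point and add $q/(1+q^3z_i)$ to its $i$-th coordinate, for positive integers $z_i$. The point stays in all the balls. The substitution is birational, so that our polynomials remain irreducible over $\Q(\b z)$. By Cohen's form of Hilbert's theorem \cite[Theorem 2.1]{Coh}, the number of $\b z\in\Z^s$ of size at most $Y$ at which a small irreducible polynomial fails to remain irreducible is at most $B^{O(1)}Y^{s-1/2}\log Y$, once $Y\ge B^{O(1)}$. Hence there is a small admissible $\b z$, and the lemma follows.

\section{Brauer Classes on the Line}\label{line}

Let $K$ be a small \'etale $F$-algebra of degree 1 or 2. Let $R\in F[t]$ be small, monic and separable, of degree $r\geq 1$, and let $U\subset\A^1_F$ be given by $R\ne0$. We consider a sum of $O(1)$ quaternion symbols
\[A=\sum_j(f_j,g_j),\]
where $f_j,g_j$ are small units of $K[t,R^{-1}]$. For an extension $E/F$ and a point $\xi\in U(E)$ the value $A(\xi)$ lies in ${\rm Br}(K\otimes_FE)$.

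\begin{prop}\label{P1}
If $A$ vanishes at a point of $U$ of odd degree $O(1)$ over $F$, then it vanishes at a small point of odd degree. When $K=F$ the original point may have arbitrary odd degree.
\end{prop}

We need some notation. Let $\tau_i$ run over the roots of $R$, one for each irreducible factor, and put $F_i=F(\tau_i)$. We include a further index $i=\infty$, with $F_\infty=F$, and set $\Lambda=\prod_iF_i$. For a polynomial $G$ we write $\ev(G)$ for the vector consisting of the values $G(\tau_i)$ and, in position $\infty$, the leading coefficient.

Let $\ep_i\in(K\otimes F_i)^*$ be the product of the tame symbols of the pairs $f_j,g_j$ at $\tau_i$, or at infinity. This represents the residue of $A$ there. We call a small set $S$ \emph{adequate} if, at each place outside $S$, the algebra $K$ is unramified, $R$ is integral with unit discriminant, the $f_j,g_j$ and their inverses have integral coefficients in $K[t,R^{-1}]$, and the residue field has more than $r$ elements. Adequate sets exist, and they may be enlarged. We fix one.

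A prime $\fp\notin S$ of $F_i$ is \emph{good} if $\ep_i$ is a square in $K\otimes F_{i,\fp}$. Let $L_i$ be the \'etale $F_i$-algebra whose points over any field $E\supseteq F_i$ are the square roots of $\ep_i$ in $K\otimes E$. It is small and is unramified outside $S$. Its Galois group is a 2-group, since $[K:F]\le2$. Hence $\fp$ is good if and only if some prime of $L_i$ above it has residue degree 1, and this holds as soon as one has odd residue degree.

Now let $v\notin S$, let $E/F_v$ be finite, and let $\xi\in U(E)$. If $\xi$ is integral and $R(\xi)$ is not a unit, then $\xi$ is congruent to a unique root $\sigma(\tau_i)$ of $R$, for some embedding $\sigma:F_i\to E$. We say that $\xi$ \emph{meets} the prime of $F_i$ determined by $\sigma$, with multiplicity ${\rm ord}_E(\xi-\sigma(\tau_i))$. If $\xi$ is not integral we say that it meets the prime $v$ of $F_\infty$, with multiplicity $-{\rm ord}_E(\xi)$. The formula for the tame symbol gives the following at once.

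\begin{lemma}\label{tame}
If $\xi$ meets no prime then $A(\xi)=0$. If it meets a prime of $F_i$ with multiplicity $e$, then $A(\xi)=0$ if and only if $\ep_i^e$ is a square in $K\otimes E$. In particular $A(\xi)=0$ if that prime is good.
\end{lemma}

Call a polynomial $G\in F_v[t]$ \emph{admissible} if it is separable and coprime to $R$, and $A$ vanishes at each root $\xi$, over the field $F_v(\xi)$. Our main construction is as follows.

\begin{lemma}\label{core}
Suppose that for each $v\in S$ we have an admissible $G_v$ of odd degree $O(1)$. Suppose that there is a $\lambda\in\Lambda^*$ such that $\lambda/\ev(G_v)$ is a square in $\Lambda\otimes F_v$ for each $v\in S$, and such that every prime outside $S$ at which $\lambda$ has odd valuation is good. Then $A$ vanishes at a small point of odd degree.
\end{lemma}

Nothing is assumed here about the sizes of $\lambda$ and the $G_v$.

We begin by making $\lambda$ small. The product of the primes outside $S$ at which $\lambda_i$ has odd valuation is the norm of an integral ideal $\fa$ of $L_i$. Choose $\eta\in L_i^*$ by applying Lemma \ref{ideal}(ii) to each factor of $L_i$, and replace $\lambda_i$ by $\lambda_iN_{L_i/F_i}(\eta)$. The square classes at $S$ are unchanged. The primes outside $S$ with odd valuation are now those which divide $N_{L_i/F_i}(\eta\fa)$ to an odd power. They are good, and they lie in a small set. By Lemma \ref{ideal}(i) we may therefore suppose that $\lambda$ is small.

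Let $S'\supseteq S$ be a small set outside which $\lambda$ is a unit. For $v\in S'\setminus S$ choose an element of $\Lambda\otimes F_v$, in the square class of $\lambda$, all of whose valuations are 0 or 1. Since $R$ has unit discriminant this element is $\ev(G_v)$ for an integral polynomial $G_v$ whose degree is the odd one of $r+1$ and $r+2$. By adding an integral constant times $R$ we can make $G_v$ separable. Its roots can only meet primes at which $\lambda$ has odd valuation, so that $G_v$ is admissible by Lemma \ref{tame}. Thus we have polynomials $G_v$ as in the lemma for all $v\in S'$.

We next arrange that the $G_v$ have a common odd degree $N=O(1)$, and that $\ev(G_v)=\lambda$ exactly. Take $N$ odd and so large that $e=(N-\deg G_v)/2$ exceeds $r$ for every $v\in S'$. Write $\lambda=\ev(G_v)\mu^2$, and choose $P\in F_v[t]$ of degree $e$ with $\ev(P)=\mu$. On adding a constant times $R$ we may assume that $P$ is separable and coprime to $G_v$.

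For each irreducible factor of $P$, with root $\xi$ and field $E=F_v(\xi)$, choose $a_\xi\in E^*$ such that $A(\xi)$ vanishes over $E(\sqrt{a_\xi})$. If $v$ is infinite we can take $a_\xi=-1$. If $v$ is finite any quadratic field extension other than $K\otimes E$ will do. Choose $h\in F_v[t]$ of degree less than $e$ with $R(\xi)h(\xi)=a_\xi$ for each $\xi$, and put
\[P_\delta=P^2-\delta^2Rh.\]
Then $\ev(P_\delta)=\mu^2$, and as $\delta\to0$ we have
\[\delta^{-2}P_\delta(\xi+\delta T)\longrightarrow P'(\xi)^2T^2-a_\xi.\]
Hence, for $\delta\ne0$ sufficiently near to zero, $P_\delta$ has two distinct roots close to $\xi$, each generating $E(\sqrt{a_\xi})$ over $F_v$. (The field generated contains $E$, by Krasner's Lemma or its archimedean analogue.) This accounts for all the roots. Since $A$ is locally constant it vanishes at each of them, and we may replace $G_v$ by $G_vP_\delta$.

We now pass to a global polynomial. There is a small $G_*\in F[t]$ of degree $N$, integral outside $S'$, with $\ev(G_*)=\lambda$. The polynomials of degree $N$ with $\ev(G)=\lambda$ are then
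\[G=G_*+Rh,\qquad\deg h<N-r.\]
Let $V$ parametrize those $h$ for which $G$ is separable, together with an isomorphism, over $K[t]/(G)$, between $\bigotimes_j(f_j,g_j)$ and a matrix algebra. The map $V\to\A^{N-r}$ is small. It is smooth, being the restriction of scalars of a torsor under a projective linear group along a finite \'etale map. The polynomials $G_v$ show that $V(F_v)\ne\emptyset$ for $v\in S'$.

By Lemma \ref{ideal}(iii) there is a small prime $\ell\notin S'$ which splits completely in every $L_i$. Lemma \ref{loc}(i) then gives a small $h$, integral away from $S'$ and $\ell$, such that $G$ is admissible at each $v\in S'$. It is admissible above $\ell$, since all primes there are good. At the remaining places $G$ is integral and $\ev(G)$ is a unit, so that its roots meet no prime. Thus $G$ is admissible everywhere. If $\xi$ is a root of an irreducible factor of odd degree then $A(\xi)$ vanishes over every completion of $F(\xi)$, and hence vanishes. This proves Lemma \ref{core}.
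\bigskip

We can now prove the first part of Proposition \ref{P1}. Let $G$ be the minimal polynomial of the given point. By Minkowski's theorem we can scale $G$ so that its coefficients generate an integral ideal of small norm. After enlarging $S$ we may therefore assume that $G$ is primitive outside $S$. We take $G_v=G$ for all $v\in S$, and $\lambda=\ev(G)$.

Suppose that $G(\tau_i)$ has odd valuation at $\fp\notin S$. Then the same holds for some primitive irreducible factor $G_1$ of $G$ over $F_{i,\fp}$. Its reduction is not constant, so that it has an integral root $\xi$, which meets $\fp$. The valuation of $G_1(\tau_i)$ is $ef$, where $f$ is the residue degree of $E=F_{i,\fp}(\xi)$ over $F_{i,\fp}$, and $e={\rm ord}_E(\xi-\tau_i)$. Since $e$ is odd and $A(\xi)=0$, Lemma \ref{tame} shows that $\ep_i$ is a square in $K\otimes E$. Since $f$ is odd and $\ep_i$ is a unit, it follows that $\fp$ is good. For $i=\infty$ one argues in the same way with the reciprocal polynomial. Hence Lemma \ref{core} applies.
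\bigskip

It remains to bound the degree when $K=F$. We use the Riemann--Roch theorem for a maximal order, in the manner of Witt and Salberger. For conic bundles a result of this kind is due to Colliot-Th\'el\`ene and Coray \cite{CTC}.

Suppose that $A$ vanishes at the closed point $P\in U$, of odd degree $N$. We may assume that $A\ne0$, so that it is represented by a division algebra over $F(t)$ whose degree $e=O(1)$ is a power of 2, with $e\geq 2$. Let $\cl M$ be a maximal order in this algebra, over $\proj^1$. It is an Azumaya algebra on $U$. At any other point it is \'etale-locally a hereditary order in a matrix algebra, so that its discriminant has valuation at most $e^2$. Thus $\deg\cl M\ge-O(1)$. Moreover $\cl M(-1)$ has no non-zero section, since the reduced norm would be a non-zero section of $\cl O(-e)$. It follows that $\cl M\simeq\bigoplus\cl O(b_j)$ with every $b_j=O(1)$.

Since $A(P)=0$ there is a left ideal $\cl I\subset\cl M$ with quotient $F(P)^e$. Write $\cl I\simeq\bigoplus\cl O(a_j)$, with $a_1$ maximal. A non-zero section of $\cl I(-a_1)$ gives an injection $\cl M(a_1)\to\cl I$ of bundles of the same rank $e^2$. Hence $a_j=a_1+O(1)$ for all $j$. As $\deg\cl I=\deg\cl M-eN$, we find that $a_j=-N/e+O(1)$. Thus $\cl I(c)$ is generated by its sections for some $c=N/e+O(1)$.

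The reduced norm of a general section $x$ of $\cl I(c)$ therefore has divisor $P+Z$, where $Z$ is effective and supported on $U$. The degree $ec-N$ of $Z$ is odd and is $O(1)$. Hence $Z$ contains a point $P'$ of odd degree with odd multiplicity $\nu$. At $P'$ the cokernel of right multiplication by $x$ on $\cl M$ has length $e\nu$ over the local ring, while a simple $\cl M$-module has length $e$ times the index of $A(P')$. This index therefore divides $\nu$, whence $A(P')=0$. The proof of Proposition \ref{P1} is now complete.

\section{Families of Conics}

We also need a result for bases of higher dimension. Let $K$ be as before. A form over a product of fields will be called isotropic if it is so over each factor.

\begin{prop}\label{P2}
Let $\Phi$ be a small ternary quadratic form over $K[u_1,\dots,u_s]$. Suppose that the $[K:F]$ conjugates of $\det\Phi$ are non-zero, and that they define hypersurfaces over $\overline F$ which are irreducible (or empty) and distinct. Suppose that for every place $v$ there is a $\b u_v\in F_v^s$ with $\Phi(\b u_v)$ nondegenerate and isotropic. Then there are a small extension $F'/F$ of odd degree and a small $\b u\in F'^s$ such that $\Phi(\b u)$ is nondegenerate and isotropic over $K\otimes F'$.
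\end{prop}

Choose a small $\b p\in F^s$ with $\Phi(\b p)$ nondegenerate. This form is isotropic at all places outside a small set $S_0$. Let $P_j$ run over the irreducible factors of $N_{K/F}(\det\Phi)$ over $F$. There is at most one for each factor $K_j$ of $K$. The polynomials $P_j(\b p+t(\b b-\b p))$ are irreducible and coprime in $F[\b b,t]$, since this holds after inverting $t$, and $P_j(\b p)\ne0$.

We apply Lemma \ref{loc}(ii) to the family of nondegenerate conics, restricted from $K$ to $F$, over the open set of $\b b$ where these polynomials remain coprime. We obtain a small $\b b$ such that $\Phi(\b b)$ is nondegenerate and isotropic at each place of $S_0$, and such that the $P_j(\b p+t(\b b-\b p))$ are irreducible and coprime in $F[t]$. Let $\tau_j$ be a root of the $j$-th of them.

On diagonalizing $\Phi(\b p+t(\b b-\b p))$ we obtain a small symbol $A$ on an open set $U$, as in Section \ref{line}, which vanishes exactly where the form is isotropic. We include the $\tau_j$ among the roots of $R$, and take an adequate set $S$. For each $v$ there is a $t_v\in U(F_v)$ with $A(t_v)=0$, since we may take $t_v$ close to 0 or to 1. For $v\notin S$ we may choose instead an integral $t_v$ with $R(t_v)$ a unit.

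We shall apply Lemma \ref{core} with $G_v=t-t_v$ and $\lambda_\infty=1$. At a root of $R$ not conjugate to any $\tau_j$ the residue is trivial, so that every prime is good. There we choose $\lambda_i$ by weak approximation.

Exactly one conjugate of $\det\Phi$ vanishes at $\tau_j$. Thus $K_j$ embeds into $F_j=F(\tau_j)$. Moreover the residue $\ep_j$ is trivial except for a single component $e_j\in F_j^*$, and a prime of $F_j$ is good precisely when $e_j$ is a square there. By Faddeev's theorem the component of $A$ over $K_j$ differs from
\[{\rm Cor}_{F_j(t)/K_j(t)}(e_j,t-\tau_j)\]
by an element of ${\rm Br}(K_j)$. Evaluating at the points $t_v$ and summing the local invariants we find that
\[\sum_{v\in S}\ \sum_{\fp\mid v}{\rm inv}_\fp(e_j,t_v-\tau_j)=0.\]
By Dirichlet's theorem there is a $\lambda_j\in F_j^*$ which has the square class of $t_v-\tau_j$ at each place in $S$, and is a unit outside $S$ except at one prime, where it has valuation 1. The reciprocity law for $(e_j,\lambda_j)$ shows that this prime is good. Proposition \ref{P2} now follows from Lemma \ref{core}.

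\section{Singular Pairs}

Our goal in this section and the next is the following.

\begin{prop}\label{P3}
Let $Q_1,Q_2$ be a small pair over $F$ in $n\ge7$ variables. Suppose that every non-trivial linear combination over $\overline F$ has rank at least $3$, and that there is a nonsingular zero over every completion of $F$. Then there is a small zero over $F$.
\end{prop}

We write $M_1,M_2$ for the symmetric matrices of the forms, and $\cl V$ for the projective variety $Q_1=Q_2=0$. The pair is nonsingular if and only if $\det(\lambda M_1+\mu M_2)$ is non-zero with distinct linear factors (Reid \cite[Proposition 2.1]{Reid}).

If this determinant vanishes identically, then $M_1+tM_2$ annihilates a non-zero vector $\x(t)$ whose entries are minors or zero, up to sign. On differentiating the relation $Q_1(\x(t))+tQ_2(\x(t))=0$ we obtain
\begin{equation}\label{kernel}
Q_1(\x(t))=Q_2(\x(t))=0,
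\end{equation}
and there is a small zero.

Otherwise we may suppose that $M_2$ is invertible. For an eigenvalue $\theta$ of $M_2^{-1}M_1$ let $N_\theta$ be the restriction of $Q_2$ to the eigenspace, which is defined over $F(\theta)$. The restriction of $Q_1$ is $\theta N_\theta$, and distinct eigenspaces are orthogonal for both forms. If $N_\theta$ has a non-trivial zero over $F(\theta)$ then it has a small one, and the sum of its conjugates is a small zero of the pair. If no $N_\theta$ has a zero then each is nondegenerate, so that $M_2^{-1}M_1$ is semisimple. In this case we call the pair \emph{reduced}.

Thus a small pair either has a small zero or is reduced. For a reduced pair the rank of $Q_1-\theta Q_2$ is $n$ minus the multiplicity of $\theta$. Moreover every zero over $F$ is nonsingular, since a singular zero would be a zero of some $N_\theta$ with $\theta\in F$.

\begin{lemma}\label{sing}
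Let $5\le n\le7$, and let $Q_1,Q_2$ be a small reduced singular pair, in whose pencil over $\overline F$ every form has rank at least $3$. Suppose that there is a nonsingular zero over every completion and, if $n\le6$, that there is a zero over $F$. Then there is a small zero over $F$.
\end{lemma}

The variety $\cl V$ is absolutely irreducible, by \cite[Lemma 3.2]{HB}, so that its nonsingular points over each $F_v$ are Zariski-dense. By Lemma \ref{odd} we are free to make small extensions of odd degree. There are three cases.

\subsection{Case 1.}
Suppose that some $\theta\in F$ has multiplicity at least 3. After a small change of variables the equations become
\begin{equation}\label{shape}
Q(\x)=0,\qquad G(\x)=N(\y),
\end{equation}
where $\y$ runs over the eigenspace, and $Q$ and $N$ are nondegenerate of rank at least 3. The form $Q$ is isotropic by the Hasse--Minkowski theorem. We may therefore take $Q=x_1x_2-Q'(x_3,\dots)$, and consider its zeros
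\begin{equation}\label{param}
\x(\b u)=(1,Q'(\b u),\b u).
\end{equation}
If $G(\x(\b u))$ vanishes identically we take $\y=\b 0$. Otherwise let $S$ be a small set outside which $N$ is isotropic. Lemma \ref{loc} gives a small $\b u$ such that $G(\x(\b u))$ is non-zero and is represented by $N$ at each place of $S$. It is then represented at every place, and hence by a small vector over $F$.

\subsection{Case 2.}
Suppose that there is just one multiple eigenvalue, of multiplicity 2. We again have (\ref{shape}) and (\ref{param}). Now $N$ is binary, and $Q,G$ is a nonsingular pair in $n-2$ variables. If $n\ge6$ the variety $Q=G=0$ is absolutely irreducible, so that Proposition \ref{P2} applies to $N(\y)-G(\x(\b u))z^2$. Lemmas \ref{cas} and \ref{odd} then produce a small zero.

If $n=5$ there is a single parameter $u=t$. The condition that $N$ should represent a non-zero value $G(\x(t))$ is the vanishing of a small symbol. Consider the given zero $(\x,\y)$, for which $\x\ne\b 0$. If $x_1=0$ or $G(\x)=0$ then $\x$ is small after rescaling, and we can take $\y$ small too. Otherwise the symbol vanishes at a rational point, and we apply Proposition \ref{P1}.

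\subsection{Case 3.}
In the remaining case there are either two conjugate triple eigenvalues, or else two or three double eigenvalues and none of higher multiplicity. After a cubic extension, if necessary, we have a Galois-stable pair $\theta,\theta'$ of eigenvalues of multiplicity $c=2$ or 3. Let $K$ be the corresponding quadratic \'etale algebra. The sum of the two eigenspaces is identified with $K^c$. The two equations are equivalent to the single equation $Q_1-\theta'Q_2=0$ over $K$, which takes the shape
\[N(\y)=G(\x),\qquad\y\in K^c,\quad\x\in F^{n-2c}.\]
Here $N$ and $G$ are small nondegenerate forms over $K$.

If $n-2c=0$ we require $N$ to be isotropic, and if $n-2c=1$ we require it to represent $G(1)$. These conditions hold everywhere locally, and so there is a small solution.

If $n-2c=2$ then $n=6$ and $c=2$. The condition that $N$ should represent an invertible value $G(1,t)$ is the vanishing of a small symbol over $K$. Consider the given zero $(\x,\y)$. If $x_1=0$, or if $G(\x)$ is not invertible, then $\x$ is small after rescaling, and Lemma \ref{cas} suffices. Otherwise the symbol vanishes at a point of degree 1, and we use Proposition \ref{P1}.

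Finally, if $n-2c=3$ then $n=7$ and $c=2$. The two conjugates of $G$ define nonsingular conics. These are distinct, since otherwise there would be a triple eigenvalue. Hence Proposition \ref{P2} applies to $N(\y)-G(1,u_1,u_2)z^2$. This completes the proof of Lemma \ref{sing}.

\section{Completion of the Proof of Proposition \ref{P3}}

We turn to nonsingular pairs in 7 variables. Here we use the following result of Wei. It is the main step in the smooth case of \cite[Theorem 1.1]{Wei}, described in \S1 of that paper and proved in \S\S3--8.

\begin{lemma}\label{wei}
Suppose that a nonsingular pair in $7$ variables over a number field has a zero over every completion. Consider the variety which parametrizes a quadric in the pencil together with a plane contained in it. This variety is smooth and geometrically integral, and it has a closed point of odd degree.
\end{lemma}

Diagonalize $Q_1+tQ_2$ over a small ring $F[t,R^{-1}]$, with unit entries. The class $A$ of its even Clifford algebra is then a sum of small symbols. It vanishes wherever the form splits off three hyperbolic planes. By the moving lemma for zero-cycles we may take the point in Lemma \ref{wei} to lie above $U$. Proposition \ref{P1} therefore gives a small $\xi$ of odd degree with $A(\xi)=0$. We replace $F$ by $F(\xi)$ and put $Q=Q_1+\xi Q_2$.

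At a finite place, a form of rank 7 with trivial even Clifford class splits off three hyperbolic planes. At a real place it either does so or is definite, and the latter is impossible since the pair has a real zero. By the Hasse--Minkowski theorem and Lemma \ref{cas} a small change of variables now produces
\[Q=\x\cdot\y+cz^2,\qquad\x,\y\in F^3.\]
For a skew-symmetric $3\times3$ matrix $T$ and a vector $\b w$, the equations
\[z=\b w\cdot\x,\qquad\y=T\x-c(\b w\cdot\x)\b w\]
define a plane in the quadric $Q=0$. Distinct points $\b u=(T,\b w)\in\A^6$ give distinct planes. Let $\Phi(\b u)$ be the restriction of $Q_2$ to this plane, as a form in $\x$. It suffices to verify the hypotheses of Proposition \ref{P2}.

Over $\overline F$, let $\Sigma$ be the variety of pairs $(P,\Pi)$ where $P\in\cl V$, and $\Pi$ is a plane through $P$ lying both in $Q=0$ and in the tangent space to $\cl V$ at $P$. The form $Q_2$ is degenerate on a plane $\Pi$ in $Q=0$ exactly when $\Pi$ occurs in $\Sigma$. Take coordinates in which $Q=\sum X_i^2$ and $Q_2=\sum\alpha_iX_i^2$, with distinct $\alpha_i$, and put $Q_3=\sum\alpha_i^2X_i^2$.

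The space $P^\perp/P$ is nondegenerate for $Q$, of dimension 5. The tangent space modulo $P$ is the orthogonal complement in it of the non-zero vector $(\alpha_iP_i)_i$. Thus $Q$ induces on it a quaternary form of rank at least 3, whose determinant is $Q_3(P)$ up to squares. The fibre of $\Sigma$ above $P$ is the variety of lines on this quadric surface, and so is always a curve.

Any common zero of $Q,Q_2,Q_3$ has at least four non-zero coordinates, by Vandermonde's formula, so that these three quadrics meet transversally. Hence $Q_3$ has a simple zero along a divisor of $\cl V$, and $Q_3/X_1^2$ is not a square in the function field. The two rulings of the generic quadric surface are therefore conjugate. It follows that $\Sigma$ has dimension 5, with only one component of that dimension. Consequently $\det\Phi$ is non-zero, and the hypersurface which it defines in $\A^6$ is irreducible or empty.

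For local solubility, consider the variety of pairs $(P,\b u)$ where $P\in\cl V$ lies on the plane given by $\b u$. It is a bundle of affine spaces over the open set $\x\ne\b 0$ in $\cl V$, since the conditions $\b w\cdot\x=z$ and $T\x=\y+cz\b w$ are consistent and of rank 3. It is therefore smooth and absolutely irreducible, and its points over each $F_v$ are Zariski-dense. It maps onto $\A^6$, so that some of these points have $\det\Phi(\b u)\ne0$. Thus Proposition \ref{P2} applies, and Lemmas \ref{cas} and \ref{odd} give a small zero. Together with Lemma \ref{sing} this proves Proposition \ref{P3} for $n=7$.
\bigskip

Now let $n\ge8$. We may assume that the pair is reduced. The singular locus of $\cl V$ is then the union of the quadrics $N_\theta=0$, and has dimension at most $n-5$. By Bertini's theorem there is a small subspace $W_0\subset F^n$ of dimension 4 on which the pair is nonsingular. Outside a small set $S$ the corresponding curve of genus one has smooth reduction. It then has a point over the residue field, and hence over $F_v$.

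Consider the variety of $(\b w_1,\b w_2,\b w_3,\x)$ such that $W=W_0+\langle\b w_1,\b w_2,\b w_3\rangle$ has dimension 7, and $\x$ is a nonsingular zero of the restriction of the pair to $W$. It is smooth over $\A^{3n}$. It has points over every $F_v$, since we may take $W$ to contain a nonsingular zero and two vectors on which the gradients there are independent. Lemma \ref{loc} gives a small $W$ with nonsingular zeros at each place of $S$, and hence at every place. All forms in the pencil have rank at least 3 on $W_0$, and so on $W$. The proposition therefore follows from the case $n=7$.

\section{Deduction of Theorem \ref{T1}}\label{secT1}

We scale the pair so that one coefficient is 1, and replace the parameter $B$ by $mB$. Then $k$, $m$ and the forms are small. Proposition \ref{P3} provides a small zero. Hence there are small coordinates in which
\[Q_1=X_1X_2+R_1(X_2,\dots,X_n),\qquad Q_2=X_1X_3+R_2(X_2,\dots,X_n).\]
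Put $t=X_3/X_2$, and let $Y$ be the open subset of the affine cone over $\cl V$ on which $X_2\ne0$ and $Q_2-tQ_1$ is nondegenerate. The map $t:Y\to\A^1$ is smooth. Its fibre $Y_t$ is the open set $X_2\ne0$ in the cone
\begin{equation}\label{fibre}
(R_2-tR_1)(X_2,tX_2,X_4,\dots,X_n)=0,
\end{equation}
which is defined by a nondegenerate form in $n-2\ge5$ variables.

We shall express the approximation conditions algebraically. Let $\omega_1,\dots,\omega_d$ be a small integral basis of $k$. Let $b$ be a small integer exceeding $\sum_j|\omega_j|_v$ for each infinite $v$, and put $\mu=m/(1+m^3b)$. Given $\b a\in k^n$ we define coordinates $y_{ij}$ over $\Q$ by
\[x_i=a_i+\mu\sum_jy_{ij}\omega_j,\]
where the $x_i$ are the original variables. The vectors $\x_v$ have coordinates $y_{ij}$ in $\Q_p$ for each $p\mid m$, and in $\R$. By the construction in the proof of Lemma \ref{loc}(i) we can choose a small $\b a$ such that these satisfy
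\begin{equation}\label{box}
|y_{ij}|_p\le1\quad(p\mid m),\qquad|y_{ij}|_\infty<\tfrac12m_0^{-1/2},
\end{equation}
where $m_0$ is the product of the primes dividing $m$. Any $\x\in k^n$ satisfying (\ref{box}) then approximates the $\x_v$ as required.

Over each of the fields concerned, (\ref{box}) is equivalent to the solubility of
\[w_{ij}^2-w_{ij}+m_0y_{ij}^2=0,\qquad2w_{ij}\ne1.\]
For $p\mid m$ this follows from Hensel's Lemma, and the fact that $m_0y^2$ has odd negative valuation when $|y|_p>1$. These equations define a small variety $V$ which is \'etale over the restriction of scalars of $Y$ to $\Q$. Since $Y$ is dense in the cone, $V$ has points over $\R$, and over $\Q_p$ for $p\mid m$.

Lemma \ref{loc}, whose proof does not need $D$ to be even, now gives a small $t\in k$ above which $V$ has points over all these fields. The form (\ref{fibre}) is then indefinite at every real place, and so has a small zero. As in (\ref{param}), a dense open subset of $Y_t$ has a small isomorphism with an open subset of $\A^{n-3}$. A second application of Lemma \ref{loc}, to the part of $V$ above this subset, produces a small point of $Y_t(k)$ satisfying (\ref{box}). This proves Theorem \ref{T1}.

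\section{Deduction of Theorem \ref{T2}}

In this section the constants implied by $\ll$ may depend on $n$ and $d$, but those in exponents depend only on $d$. We again take one coefficient to be 1. Let $\b z$ be a zero over $k$.

We begin with some easy cases. If the determinant of the pencil vanishes identically, (\ref{kernel}) gives a zero of height $\ll B^n$. Otherwise each degenerate form in the pencil over $k$ has height $\ll B^{O(n)}$, and its radical has height $\ll B^{O(n^2)}$. If $\b z$ lies in such a radical we apply Lemma \ref{cas} there, to a second generator of the pencil. We may therefore assume that $\b z$ is nonsingular. If a form in the pencil over $k$ has rank at most 2 it is then a product of linear forms over $k$. We apply Lemma \ref{cas} on the hyperplane, given by one of these, which contains $\b z$. Thus we may assume that all forms in the pencil over $k$ have rank at least 3.

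For $n\ge5$ the same then holds over $\overline k$, since a root of the determinant with multiplicity exceeding $n/2$ is rational. So if $5\le n\le8$ the theorem follows from Lemma \ref{sing} and Proposition \ref{P3}, a pair which is not reduced having a small zero anyway. A nonsingular pair with $n\le3$ has finitely many projective zeros, all of which are small. A reduced singular pair with $n\le4$ contains a form of rank at most 2 over $\overline k$. This can be irrational only if $n=4$ and there are two conjugate double eigenvalues. The equations then say that $N_\theta(\y)=0$, which has no non-trivial solution. We may therefore suppose that $n\ge9$.

We shall cut down to $O_d(1)$ variables, using two lemmas.

\begin{lemma}\label{nons}
Consider a pair over a field of characteristic zero, whose determinant does not vanish identically. Suppose that every form in the pencil over that field has rank at least $3$ and has a nonsingular zero. If the pair has a zero then it has a nonsingular zero.
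\end{lemma}

If the given zero is singular we may take it to be $(1,0,\dots,0)$, with $Q_1$ independent of $X_1$, and $Q_2=X_1L+Q'$ for forms $L,Q'$ in the other variables. Here $L\ne0$, by the condition on the determinant. The quadric $Q_1=0$ is irreducible and has a nonsingular point, and hence has one with $L\ne0$. Solving for $X_1$ gives the required zero.

\begin{lemma}\label{real}
Let $v$ be a real place at which every non-trivial real combination of $Q_1$ and $Q_2$ is indefinite. Then this remains true on the span of some set of at most $12$ vectors in $\Z^n$, each of size $\ll B^{O(n^2)}$.
\end{lemma}

Let $\delta>0$ be the minimum, for $\max(|\lambda|,|\mu|)=1$, of the largest eigenvalue of $\lambda M_1+\mu M_2$. We claim that $\delta\gg B^{-O(n^2)}$. It is enough to show that $\delta$ is a root of a non-zero polynomial over $k$, of degree $O_n(1)$ and height $\ll B^{O(n^2)}$.

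By symmetry we may suppose that $\delta=\rho(t_0)$ with $|t_0|\le1$, where $\rho(t)$ is the largest eigenvalue of $M_1+tM_2$. The claim is clear if $\delta$ is an eigenvalue of $M_1$ or of $M_1\pm M_2$. Otherwise $\rho$ has a local minimum at $t_0$. Let $P(t,z)$ be the product of the distinct irreducible factors of $\det(zI-M_1-tM_2)$ in $k[t,z]$ which involve $t$. Its height is $\ll B^n$. The other factors do not vanish at $z=\delta$, so that $P(t,\rho(t))=0$ near $t_0$. If $\partial P/\partial t$ were non-zero at $(t_0,\delta)$, the implicit function theorem would make the continuous function $\rho$ injective near $t_0$, which is impossible. Hence $\delta$ is a root of the resultant of $P$ and $\partial P/\partial t$ with respect to $t$. This is non-zero and has height $\ll B^{O(n^2)}$, as claimed.

By the definition of $\delta$, the convex hull of the image of the unit sphere under $(Q_1,Q_2)$ contains the four points $(\pm\delta,0)$ and $(0,\pm\delta)$. Each is a convex combination of three points of the image. We therefore have 12 unit vectors such that every combination with $\max(|\lambda|,|\mu|)=1$ takes a value at least $\delta$ at one of them. That value stays positive when we pass to rational approximations with a suitable denominator $\ll B^{O(1)}\delta^{-1}$. Since this applies both to a combination and to its negative, the lemma follows.
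\bigskip

We return to the theorem. A semidefinite form vanishing at $\b z$ would have $\b z$ in its radical. As $\b z$ is nonsingular, Lemma \ref{real} therefore applies at each real place.

On a general subspace $W_0$ of dimension 9, each of the finitely many degenerate forms in the pencil over $\overline k$ either keeps its rank or has rank 9. Moreover every other form has rank at least 8 there, and some have rank 9. This is because, for a given nondegenerate form, the subspaces on which it has corank at least 2 have codimension 3 in the Grassmannian. We may choose such a $W_0$ spanned by integer vectors of size $O_n(1)$.

A form in the pencil with rank at most 4 is defined over $k$, since $n-4>n/2$. It has $\b z$ as a nonsingular zero and keeps its rank on $W_0$, so that it has a nonsingular zero in $W_0$. At a finite place, forms of rank at least 5 automatically have nonsingular zeros. Furthermore any pair in 9 variables has a zero at such a place, by Dem'yanov's theorem (see \cite{BLM}). Thus Lemma \ref{nons} gives a nonsingular zero in $W_0$ at every finite place.

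Let $W$ be spanned by $W_0$ and the vectors from Lemma \ref{real}, for all the real places. Then $9\le\dim W\le9+12d$, and the restricted pair has height $\ll B^{O(n^2)}$. If its determinant vanishes identically we use (\ref{kernel}). Otherwise we recall that a real pair in at least 3 variables with no definite combination has a zero (Calabi \cite{Cal}). By Lemma \ref{nons} there is then a nonsingular zero in $W$ at each infinite place too. Proposition \ref{P3}, applied in $O_d(1)$ variables, now gives a zero of height $\ll B^{O(n^2)}$. This proves Theorem \ref{T2}.

\section{Proof of Theorem \ref{T3}}

Kneser's form (see the addendum to \cite{Cas}) forces its variables to lie close to a geometric progression. We shall place such a form inside a pencil, in such a way that the common ratio is far smaller than the reciprocal of the height of the pencil.

Let $N=\lfloor n/8\rfloor\ge3$ and $m=n-3-4N$. Let $T\ge2$ be an integer, and put $a=T^{-2N}$. We define
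\[\Gamma_N(x,w;z_0,\dots,z_{N-1})=(x-z_0)^2+\frac1{T^2-1}\sum_{i=1}^N(z_{i-1}-Tz_i)^2,\]
where $z_N=w$. Since
\[x-T^Nw=(x-z_0)+\sum_{i=1}^NT^{i-1}(z_{i-1}-Tz_i),\]
Cauchy's inequality shows that the minimum of $\Gamma_N$ over $\b z$ is $(T^{-N}x-w)^2$. We now take
\begin{align*}
Q_1&=\sum_{i=1}^{m-1}x_i^2+\tfrac34x_m^2+\Gamma_N(y,w;\b z)-\tfrac12w^2,\\
Q_2&=-2\sum_{i=0}^{m-1}x_ix_{i+1}+y^2+\Gamma_N(x_0,0;\b z')+\Gamma_{2N}(y,0;\b z'').
\end{align*}
There are $m+3+4N=n$ variables, and $H(Q_1,Q_2)\ll T^2$. We have
\[(T^{-N}y-w)^2-\tfrac12w^2=\tfrac12(w-2T^{-N}y)^2-ay^2.\]
Thus on completing squares, without altering $\x$ or $y$, we obtain
\[Q_1=A_1(\x)-ay^2+P_1,\qquad Q_2=A_2(\x)+(1+a^2)y^2+P_2.\]
Here $P_1$ and $P_2$ are positive definite, in disjoint sets of $N+1$ and $3N$ new variables, and
\[A_1=\sum_{i=1}^{m-1}x_i^2+\tfrac34x_m^2,\qquad A_2=ax_0^2-2\sum_{i=0}^{m-1}x_ix_{i+1}.\]
If we put $c=(1-3a^2)/4$ then
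\begin{equation}\label{kneser}
(1+a^2)A_1+aA_2=\sum_{i=0}^{m-1}(x_{i+1}-ax_i)^2-cx_m^2.
\end{equation}

To see that there is a rational zero we take $x_i=a^i$. Then (\ref{kneser}) is negative and $A_1>0$, so that there is a rational $y$ with
\[A_1/a<y^2<-A_2/(1+a^2).\]
It remains to represent two positive rationals by $P_1$ and $P_2$. This is possible, since each has at least 4 variables.

Now consider any zero, scaled to be a primitive integer vector in the original variables. The relation $(1+a^2)Q_1+aQ_2=0$ gives
\[\sum_{i=0}^{m-1}(x_{i+1}-ax_i)^2+(1+a^2)P_1+aP_2=cx_m^2.\]
If $x_m=0$ then $\x=\b 0$ and $P_1=P_2=0$, whence $y=0$ and the whole vector vanishes. Thus $|x_m|\ge1$. Cauchy's inequality yields
\[|x_m-a^mx_0|\le\Big(\frac{c}{1-a^2}\Big)^{1/2}|x_m|\le\tfrac12|x_m|,\]
so that
\[|x_0|\ge\tfrac12T^{2Nm}\gg_nH(Q_1,Q_2)^{Nm}.\]
Finally $Nm\ge(n-7)^2/16$. As $T\to\infty$ the least zero becomes arbitrarily large, and hence so does the height of the pair. This completes the proof.

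\begin{thebibliography}{99}

\bibitem{BLM} B.J. Birch, D.J. Lewis and T.G. Murphy, Simultaneous quadratic forms, \emph{Amer. J. Math.} 84 (1962), 110--115.

\bibitem{Bru} A. Brumer, Remarques sur les couples de formes quadratiques, \emph{C. R. Acad. Sci. Paris} 286 (1978), 679--681.

\bibitem{Cal} E. Calabi, Linear systems of real quadratic forms, \emph{Proc. Amer. Math. Soc.} 15 (1964), 844--846.

\bibitem{Cas} J.W.S. Cassels, Bounds for the least solutions of homogeneous quadratic equations, \emph{Proc. Cambridge Philos. Soc.} 51 (1955), 262--264; addendum, 52 (1956).

\bibitem{Coh} S.D. Cohen, The distribution of Galois groups and Hilbert's irreducibility theorem, \emph{Proc. London Math. Soc.} (3) 43 (1981), 227--250.

\bibitem{CT} J.-L. Colliot-Th\'el\`ene, Retour sur l'arithm\'etique des intersections de deux quadriques, with an appendix by A. Kuznetsov, arXiv:2208.04121.

\bibitem{CTC} J.-L. Colliot-Th\'el\`ene and D. Coray, L'\'equivalence rationnelle sur les points ferm\'es des surfaces rationnelles fibr\'ees en coniques, \emph{Compositio Math.} 39 (1979), 301--332.

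\bibitem{CTSSD} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer, Intersections of two quadrics and Ch\^atelet surfaces, I, II, \emph{J. Reine Angew. Math.} 373 (1987), 37--107; 374 (1987), 72--168.

\bibitem{CTSkSD} J.-L. Colliot-Th\'el\`ene, A.N. Skorobogatov and P. Swinnerton-Dyer, Rational points and zero-cycles on fibred varieties: Schinzel's hypothesis and Salberger's device, \emph{J. Reine Angew. Math.} 495 (1998), 1--28.

\bibitem{Fuk} L. Fukshansky, Heights and quadratic forms: on Cassels' theorem and its generalizations, arXiv:1204.1938.

\bibitem{HW} Y. Harpaz and O. Wittenberg, On the fibration method for zero-cycles and rational points, \emph{Ann. of Math.} (2) 183 (2016), 229--295.

\bibitem{HB} D.R. Heath-Brown, Zeros of pairs of quadratic forms, \emph{J. Reine Angew. Math.} 739 (2018), 41--80; arXiv:1304.3894.

\bibitem{vI} J.-W.M. van Ittersum, Quantitative results on Diophantine equations in many variables, \emph{Acta Arith.} 194 (2020), 219--240.

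\bibitem{Mol} A. Molyakov, Le principe de Hasse pour les intersections de deux quadriques dans $\proj^7$, arXiv:2305.00313.

\bibitem{MS} A. Morgan and A.N. Skorobogatov, Hasse principle for intersections of two quadrics via Kummer surfaces, preprint (2024).

\bibitem{Reid} M. Reid, \emph{The complete intersection of two or more quadrics}, Ph.D. thesis, Cambridge, 1972.

\bibitem{Sal} P. Salberger, Zero-cycles on rational surfaces over number fields, \emph{Invent. Math.} 91 (1988), 505--524.

\bibitem{Spr} T.A. Springer, Sur les formes quadratiques d'indice z\'ero, \emph{C. R. Acad. Sci. Paris} 234 (1952), 1517--1519.

\bibitem{Vaa} J.D. Vaaler, Small zeros of quadratic forms over number fields, \emph{Trans. Amer. Math. Soc.} 302 (1987), 281--296.

\bibitem{Wei} D. Wei, Intersections of two quadrics in $\proj^5$ and $\proj^6$, arXiv:2612.12782.

\bibitem{Wit} O. Wittenberg, \emph{Intersections de deux quadriques et pinceaux de courbes de genre 1}, Lecture Notes in Math. 1901, Springer, 2007.

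\end{thebibliography}

\end{document}
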